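\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\def\ep{\epsilon}
\def\pa{\partial}
\def\les{\lesssim}
\def\lap{\lessapprox}
\def\T{\mathbb T^3}
\def\E{\mathbb E}
\def\D{\mathcal D}
\def\loc{\mathrm{loc}}
\def\rr{\mathfrak r}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{Def}{Definition}

\begin{document}
\title{On the mean field limit in general relativity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Einstein--Vlasov system from an $N$-body problem for the Einstein equations. The bodies are solitons of $N$ nonlinear Klein--Gordon fields which interact only through gravitation. They have mass $1/N$ and radius $N^{-\beta}$, $\frac13\le\beta<\frac5{14}$, so for $\beta>\frac13$ they fill a vanishing fraction of space. Given a smooth solution of the Einstein--Vlasov system on $[0,T]\times\T$ with bounded momenta, we draw the initial positions and velocities independently from its distribution function. With probability tending to one, the $N$-body spacetime exists up to time $T$ and is close to the given one, and the bodies follow its geodesics with mean square error $N^{-1+\delta}$, for any $\delta>0$. The field equations are not regularized, and no symmetry or smallness is assumed.
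\end{abstract}

\section{Introduction}
The Einstein--Vlasov system is meant to describe a large number of bodies which interact only through gravitation \cite{And}. The mean field problem asks for a proof that it does. In general relativity the microscopic model is already an issue. The field equations do not admit point masses \cite{GT}, and the source cannot be smeared at will, because the Bianchi identities force it to be conserved. The bodies must therefore be made of matter with its own dynamics. We use solitons, one complex scalar field for each body, and consider the system
\begin{equation}\label{EQ}
G(g)=\frac1N\sum_{i=1}^NT[\phi_i],\qquad \ep^2\Box_g\phi_i=V'(\phi_i),\qquad \ep=N^{-\beta}.
\end{equation}
Here $G$ is the Einstein tensor, $V(\phi)=\frac12|\phi|^2-\frac16|\phi|^6+\frac18|\phi|^8\ge0$, and
\[
T_{\mu\nu}[\phi]=\frac1{m_0\ep^3}\Big(\ep^2\jp{\pa_\mu\phi,\pa_\nu\phi}-\tfrac12g_{\mu\nu}\big(\ep^2\jp{\pa^\lambda\phi,\pa_\lambda\phi}+2V(\phi)\big)\Big),\qquad\jp{a,b}=\mathrm{Re}\,a\bar b.
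\]
In Minkowski space the matter equation has a stable soliton $e^{i\omega t/\ep}Q(x/\ep)$, see Section 2. The constant $m_0$ gives it unit mass. Thus each body in \eqref{EQ} has mass $1/N$ and radius $\ep$.

Let $(\bar g,f)$ be a smooth solution of the Einstein--Vlasov system on $[0,T]\times\T$ with spacelike slices $t=\mathrm{const}$. We assume that $f\ge0$ has compact support in the future unit mass shell and is not zero. After rescaling $\bar g$, the total rest mass is one. The flux of $f$ through the slice at time $t$ is then a probability measure $\mu_t$ with smooth density on the space of positions and velocities. The equations say that $\mu_t$ is transported by the geodesic flow and that $G(\bar g)=T_f$, where
\begin{equation}\label{Tf}
\int T_f^{\mu\nu}k_{\mu\nu}\sqrt{|\bar g|}\,dx=\int\frac{k(p,p)}{p^0}\,d\mu_t
\end{equation}
for every tensor $k$, and $p$ is the unit four-velocity.

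Let $z_1,\dots,z_N$ be independent with law $\mu_0$, and let $(t,\bar X_i(t))$ be the geodesic of $\bar g$ issuing from $z_i$. We describe a scalar field by $U=(\phi,\pi)$, $\pi=-\ep\sqrt{|g|}\,g^{0\mu}\pa_\mu\phi$, and use the norm
\[
\|U\|^2=\ep^{-3}\int_{\T}|U|^2dx,\qquad|U|^2=|\phi|^2+\ep^2|\nabla\phi|^2+|\pi|^2,
\]
in which a soliton has size one. Let $\bar U_i=(\bar\phi_i,\bar\pi_i)$ be the soliton carried along $\bar X_i$, as defined in \eqref{phibar}. Our main result is the following.

\begin{thm}\label{main}
Let $\frac13\le\beta<\frac5{14}$ and $\delta>0$. With probability tending to one as $N\to\infty$, the system \eqref{EQ} has a classical solution on $[0,T]\times\T$ with $\phi_i(0)=\bar\phi_i(0)$, for which there are $C^1$ centers $X_i=\bar X_i+\xi_i$ and phases $\theta_i$ with the following properties. Put
\[
u_i(t)=e^{-i\theta_i(t)}U_i(t,\cdot+\xi_i(t))-\bar U_i(t).
\]
\begin{itemize}
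\item[(1)] The metric converges to the Einstein--Vlasov metric:
\[
\sup_t\|g-\bar g\|_{H^1\cap L^\infty}\le N^{2\beta-1+\delta},\qquad\|\pa(g-\bar g)\|_{L^2_tL^\infty_x}\le N^{\beta-\frac12+\delta}.
\]
\item[(2)] Every body remains a soliton and stays near its geodesic:
\[
\max_i\sup_t\big(\|u_i\|+|\dot\xi_i|\big)\le N^{\beta-\frac12+\delta},\qquad\max_i\sup_t|\xi_i|\le N^{2\beta-1+\delta}.
\]
\item[(3)] In the mean square,
\[
\frac1N\sum_i\sup_t\big(\|u_i\|+|\xi_i|+|\dot\xi_i|\big)^2\le N^{-1+\delta}.
\]
\end{itemize}
\end{thm}

\begin{remark}
The conclusion holds for all initial data which are admissible in the sense of Definition \ref{adm}. We construct such data in Theorem \ref{data}.
\end{remark}
\begin{remark}
By (3), the empirical measure of the $(X_i,\dot X_i)(t)$ converges to $\mu_t$, with error $N^{-1/2+\delta}$ on each Lipschitz test function. By (2), any fixed number of trajectories converge to independent geodesics. This is propagation of chaos.
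\end{remark}
\begin{remark}
For $\beta>\frac13$ the gas is dilute. All but a vanishing part of the energy lies in the balls of radius $\ep\log N$ about the $X_i$, whose total volume tends to zero. The energy density of a body is of order $N^{3\beta-1}\to\infty$.
\end{remark}
\begin{remark}
Since each body has its own field, bodies pass through one another, as smeared particles do in other mean field limits. This makes the model collisionless. We do not treat bodies made of one common field, or black holes, and we do not claim that $\frac5{14}$ is optimal.
\end{remark}

For Newton's equations the mean field limit goes back to Braun and Hepp \cite{BH} and Dobrushin \cite{Dob} in the case of smooth forces. The inverse square force with cutoff $N^{-\beta}$ was treated for $\beta<\frac13$ by Lazarovici and Pickl \cite{LP}, for $\beta<\frac7{18}$ by Gra\ss{} \cite{Gr}, and for $\beta<\frac5{12}$ by Feistl-Held and Pickl \cite{FP}. He and Lin \cite{HL} have recently removed the cutoff for short times. Golse \cite{Go} and Lazarovici \cite{La} treated rigid extended charges coupled to the Maxwell field; see \cite{EK} for the state of the relativistic problem. In these works the field equations are linear and the particles have no internal motion.

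In general relativity, the motion of one small soliton in a vacuum spacetime was derived by Stuart \cite{St2} and, for arbitrary $T$, by Yang \cite{Ya}, in both cases for small energy density. Hintz \cite{Hi} treated one small black hole. Korzy\'nski \cite{Ko} studied a continuum limit of initial data with many black holes. Huneau and Luk \cite{HLuk} obtained massless Vlasov matter as a limit of high frequency vacuum waves. To our knowledge, Theorem \ref{main} is the first derivation of the Einstein--Vlasov system without symmetry from exact $N$-body solutions of the Einstein equations.

For a single body we use modulation theory \cite{We,GSS,St1}, together with two techniques from \cite{Ya}: Fermi coordinates combined with Gronwall's inequality on the macroscopic time scale, and an integration by parts which uses that the source of a soliton is almost stationary along its world line. The main new ingredients are a weighted estimate for gravitational waves in the random medium formed by the bodies, and a count of the bodies which leave their geodesics by more than their radius.

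In Section 2 we fix notation and recall the solitons. Section 3 outlines the proof. In Section 4 we construct a body and its potential along a geodesic, and in Section 5 we fix the gauge. Section 6 treats one body in a given metric, and Section 7 the random configuration. Theorem \ref{main} is proved in Section 8. The initial data are constructed in Section 9.

\section{Preliminaries and Solitons in Minkowski Space}
Put
\[
M=N^{-1},\qquad\sigma=N^{-1/2},\qquad s=M\ep^{-2},\qquad q=M\ep^{-3},\qquad L=\log N.
\]
Thus $s$ is the surface gravity of a body and $q$ is its density. All numerical comparisons below follow from
\begin{equation}\label{num}
s=q\ep,\qquad\sigma=\ep\sqrt s=q^{1/2}\ep^{3/2},\qquad N=q^{-1}\ep^{-3},\qquad q\ge1,\qquad q^5\ep=N^{14\beta-5}\ll1.
\end{equation}
Here $a\ll b$ means $a\le N^{-c}b$ with $c>0$ depending only on $\beta$. We take $\delta$ much smaller than all such $c$, then $\delta_0$ much smaller than $\delta$, then an integer $k\ge1000/\delta_0$, and finally $N$ large. We write
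\[
a\les b\ \text{ if }a\le C'b,\qquad a\prec b\ \text{ if }a\le N^{C\delta_0}b,\qquad a\lap b\ \text{ if }a\le N^{C\delta}b,
\]
where $C'$ is independent of $N$ and $C$ is absolute. It suffices to prove Theorem \ref{main} with $C\delta$ in place of $\delta$. We also put
\[
n=\lfloor q^2N^{5\delta}\rfloor,\qquad\ell=sN^\delta,\qquad\Lambda=L^{4/5}.
\]
Then $n\sqrt s\ll1$, $s^2\ll\sigma$ and $e^{\Lambda T}\prec1$. We divide $[0,T]$ into equal intervals $J$ of length comparable to $L^{-2}$, called windows.

The symbol $\nabla$ denotes spatial coordinate derivatives, $\pa=(\pa_t,\nabla)$ and $\D a=(a,\pa a)$. We set $\|a\|_{H^l_\ep}=\sum_{l'\le l}\|(\ep\nabla)^{l'}a\|_{L^2}$ and $\|U\|_{(l)}=\sum_{l'\le l}\|(\ep\nabla)^{l'}U\|$. In mixed norms the time variable comes first.

The following is contained in Theorems 2 and 4 of Lewin and Rota Nodari \cite{LR}.
\begin{thm}
There is $\mu_*\in(0,1)$ such that for $0<\mu<\mu_*$ the equation $-\Delta Q+\mu Q-Q^5+Q^7=0$ on $\mathbb R^3$ has a unique positive radial solution tending to zero. The operators
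\[
L_+=-\Delta+\mu-5Q^4+7Q^6,\qquad L_-=-\Delta+\mu-Q^4+Q^6
\]
have kernels spanned by $\nabla Q$ and by $Q$. As $\mu\uparrow\mu_*$, both $(\mu_*-\mu)^3\|Q\|_{L^2}^2$ and $(\mu_*-\mu)^4\frac d{d\mu}\|Q\|^2_{L^2}$ have positive limits.
\end{thm}
The profile $Q$ is a Schwartz function, and $L_-\ge0$. By uniqueness $Q$ is a minimizer under one constraint \cite{BL}, so $L_+$ has exactly one negative eigenvalue. We fix $\omega\in(0,1)$ with $\mu=1-\omega^2$ so close to $\mu_*$ that
\begin{equation}\label{slope}
\frac d{d\omega}\big(\omega\|Q\|_{L^2}^2\big)<0.
\end{equation}
Let $T_0(y)$ be the energy momentum tensor of $e^{i\omega\tau}Q(y)$ for $\ep=1$. It is even in $y$, $T_0^{0a}=0$ and $\pa_aT_0^{ab}=0$. Hence $\int T_0^{ab}dy=0$. We choose $m_0$ so that $\int T_0^{00}dy=1$.

We use two concentration inequalities. For any fixed $A$, each holds with probability at least $1-N^{-A}$.
\begin{itemize}
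\item (Bernstein, see \cite{Pi}.) If $\chi_j$ are independent centered variables in a Hilbert space, $\|\chi_j\|\le a$ and $\sum\E\|\chi_j\|^2\le b^2$, then $\|\sum\chi_j\|\les L^{1/2}b+La$.
\item (Chernoff, see \cite{Tr}.) If $A_j$ are independent nonnegative Hermitian matrices of size at most $N^C$ and $\|A_j\|\le a$, then $\|\sum A_j\|\les\|\sum\E A_j\|+La$.
\end{itemize}
By taking a net, they hold uniformly in finitely many parameters on which the summands depend with Lipschitz constant $N^C$.

\section{The Main Idea of the Proof}
We write $g=\bar g+\psi^c+h$. Here $\psi^c$ is the sum of the Coulomb potentials of the bodies minus its mean, and $h$ is the radiation. We aim to show that $h$, in the energy norm, and the $u_i$, in the mean square, have size $\sigma$. There are three difficulties.

First, each body overlaps with about $N\ep^2$ others during its motion, and the absolute values of the resulting excitations add up to $\ep$, which is much larger than $\sigma$. We therefore subtract the linear response of the body to the potentials of independent geodesics. This is a sum of independent terms and has size $\sigma$.

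Second, vibrating bodies emit waves, and waves make bodies vibrate. At a fixed time this loop has strength $q$, which is too large for Gronwall's inequality. But a wave crosses a body quickly. After integration in time a single body has strength $s\ll1$, and the matrix Chernoff inequality shows that all bodies together have strength $L$. The loop contains two time integrations, so, as in \cite{LP}, the logarithms cost only $N^{o(1)}$.

Third, this argument needs the bodies to be within $\ep$ of independent geodesics. When $\beta>\frac13$ we cannot prove this for all of them, because a slow encounter, or the recoil from a focused wave, may move a body by $s$, which exceeds $\ep$. As in \cite{Gr,FP} we allow a set of bad bodies, but here it is not known in advance. We show that the displacement caused by a wave is quadratic in its amplitude, up to small terms, and that a wave cannot focus on many bodies. This leaves at most $n$ bad bodies, few enough to be estimated crudely.

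\section{Construction of the Bodies in Fermi Coordinates}
Extend $\bar g$ smoothly to a slightly longer time interval. Let
\[
P=\bar g^{\mu\nu}\bar\nabla_\mu\bar\nabla_\nu,\qquad\mathcal G^\lambda(g)=g^{\mu\nu}(\Gamma^\lambda_{\mu\nu}-\bar\Gamma^\lambda_{\mu\nu}),
\]
where $\bar\nabla$ is the connection of $\bar g$. The letter $S$ denotes the trace reversal of the corresponding tensor $T$.

Let $(t,\bar X(t))$ be the geodesic issuing from a point $z$ near the support of $\mu_0$. On a tube of uniform radius about it there are Fermi coordinates $(\tau,y)$, depending smoothly on $z$, in which the geodesic is $y=0$ and $\bar g$ is the Minkowski metric up to $O(|y|^2)$. Let $\chi(y)$ be a cutoff to this tube, equal to one near $0$. Put
\[
\eta=(x-\bar X(t))/\ep,\qquad\bar r=\ep+|x-\bar X(t)|.
\]
We write $O_S(a)$ for a function whose derivatives $(\ep\pa)^l$ are $O(a\jp\eta^{-l'})$ for all $l,l'$. With $Q_2$ chosen below, define
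\begin{equation}\label{phibar}
\bar\phi=\chi(y)e^{i\omega\tau/\ep}\big(Q(y/\ep)+\ep^2Q_2(\tau,y/\ep)\big),
\end{equation}
and let $\bar\pi$ and $\bar T$ be its momentum and energy momentum tensor in the metric $\bar g$. The potential of the body is the tensor with Fermi components
\[
K=\chi(y)\,\ep^{-1}K_0(y/\ep),\qquad K_0=-2\Delta^{-1}S_0.
\]
The expectation $\E$ is taken in $z$ with law $\mu_0$.

\begin{lem}\label{body}
One can choose $Q_2$ so that the following hold uniformly in $z$.
\begin{itemize}
\item[(a)] $\ep^2\Box_{\bar g}\bar\phi-V'(\bar\phi)=O_S(\ep^3)$.
\item[(b)] $\int\bar T^{\mu\nu}k_{\mu\nu}\sqrt{|\bar g|}\,dx=k(p,p)/p^0+O(\ep^2\|k\|_{C^2})$, where $p$ is the unit tangent at $(t,\bar X(t))$.
\item[(c)] $K$, $Z:=PK+2\bar S$, $G'(\bar g)K-\bar T$ and $\mathcal G'(\bar g)K$ have $l$-th derivatives $O(\bar r^{-1-l})$.
\item[(d)] $|\int b\,\bar T^{\mu\nu}\pa_\lambda K_{\mu\nu}\,dx|\les\ep^{-1}\|b\|_{C^1}$.
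\item[(e)] $\E K$ is bounded in every $C^l$, and $\E\bar T-T_f=O(\sigma)$ in every $C^l(\T)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $a^{\mu\nu}(\tau,y)$ and $a(\tau,y)$ be the quadratic Taylor terms of $\sqrt{|\bar g|}\bar g^{\mu\nu}$ and $\sqrt{|\bar g|}$. At order $\ep^2$ the equation reads
\[
L_+\mathrm{Re}\,Q_2=\pa_a(a^{ab}\pa_bQ)-\omega^2a^{00}Q-aV'(Q),\qquad L_-\mathrm{Im}\,Q_2=\omega(2a^{0b}\pa_bQ+Q\pa_ba^{0b}).
\]
The first right side is even and the second is odd. They are orthogonal to the kernels, so there is a Schwartz solution, smooth in $(\tau,z)$. This gives (a), and in Fermi components $\bar T=\ep^{-3}T_0(y/\ep)+O_S(\ep^{-1})$.

By Taylor expansion, the integrand in (b) is $\ep^{-3}(a_0(\eta)+\ep a_1(\eta))+O(\ep^{-1}\jp\eta^{-4})$ with $a_0$ even and $a_1$ odd. The integral of $a_0$ is given by the integrals of $T_0$, since $\sqrt{|\bar g|}\,dt\,dx=d\tau\,dy$ on the geodesic. This proves (b). The leading term in (d) is odd, and the next one is $O(\ep^{-1})$.

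In Fermi coordinates, $P$ and $G'(\bar g)$ differ from their flat versions by $O(|y|^2)\pa^2+O(|y|)\pa+O(1)$, and $\mathcal G'(\bar g)$ differs by $O(|y|^2)\pa+O(|y|)$. Since $T_0$ is static and conserved, $K_0$ solves the flat linearized Einstein equations with source $T_0$ in harmonic gauge. Also $|\nabla^lK_0|\les\jp y^{-1-l}$. This proves (c).

For (e), label the geodesics by their position $x'$ and velocity $v'$ at time $t$, and regard $\bar T$ and $K$ as functions of $(t,x',v',x-x')$. Derivatives in the first three arguments do not worsen their bounds, because $y$ vanishes at $x=x'$ and the phase cancels in $\bar T$. As $\mu_t$ has a smooth density, $\E K$ and $\E\bar T$ are bounded in every $C^l$. By (b) and \eqref{Tf}, $\E\bar T-T_f=O(\ep^2)$ in the dual of $C^2$. We interpolate and use $\ep^2\ll\sigma$.
\end{proof}

When a body is displaced by $\xi(t)$, its potential has to be displaced too. A rigid translation would bring in $\ddot\xi$, so we average $\xi$ over a time comparable to the distance. Let $\xi$ be $C^1$ for $t\ge0$ and vanish for $t\le0$. By a smooth partition of unity write $K=\sum_RK_R$, where $R$ is dyadic, $\ep\le R\les1$, and $K_R$ is supported where $\bar r\approx R$. Fix a probability density $\zeta\in C_c^\infty(0,1)$ and put
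\[
K^\xi(t,x)=\sum_RK_R(t,x-\xi_R(t)),\qquad\xi_R(t)=\int\xi(t-Rt')\zeta(t')\,dt'.
\]
Let $r=\ep+|x-\bar X-\xi|$ and $\xi^*(t)=\sup_{t'\le t}|\xi(t')|$.

\begin{lem}\label{shift}
Suppose $|\dot\xi|\le w$ up to time $t$, with $w$ small. Then at time $t$
\[
|\pa^lK^\xi-(\pa^lK)(t,x-\xi)|\les wr^{-1-l}\quad(l\le2),\qquad PK^\xi=(Z-2\bar S)(t,x-\xi)+O(wr^{-3}).
\]
If $\xi^*\le\ep$, then also $|\pa^l(K^\xi-K)|\les\xi^*\bar r^{-2-l}$ for $l\le1$. At $t=0$ we have $\D K^\xi=\D K$.
\end{lem}
\begin{proof}
We have $|\xi_R-\xi|\le wR$, $|\xi_R|\le\xi^*$, $|\dot\xi_R|\les\min(w,\xi^*/R)$, $|\ddot\xi_R|\les w/R$ and $|\pa^lK_R|\les R^{-1-l}$. Apply the chain rule and sum over $R$. The coefficients of $P$ change by $O(|\xi|)=O(w)$ under the translation.
\end{proof}

\section{Reduced Einstein Equations}
We impose the gauge $\mathcal G(g)=0$ and put $\psi=g-\bar g$. The Einstein equations become a wave equation with principal part $g^{\mu\nu}\bar\nabla_\mu\bar\nabla_\nu\psi$. We multiply it by $\bar g^{00}/g^{00}$ and subtract the equation for $\bar g$. With $S=M\sum S[\phi_i]$ the result is
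\begin{equation}\label{red}
P\psi=-2\frac{\bar g^{00}}{g^{00}}S+2S_f+\psi*1+\psi*\pa\psi+\pa\psi*\pa\psi+\psi*\nabla\pa\psi,
\end{equation}
where $*$ denotes products with coefficients smooth in $(t,x,\psi)$. The matter equations become
\begin{equation}\label{KG}
\ep^2g^{\mu\nu}(\pa_\mu\pa_\nu\phi_i-\bar\Gamma^\lambda_{\mu\nu}\pa_\lambda\phi_i)=V'(\phi_i).
\end{equation}
This system is locally well posed in $H^{k+1}\times H^k$, and a solution continues as long as these norms are bounded and $\psi$ is uniformly small. If the constraints and the gauge condition hold initially, the solution solves \eqref{EQ}, see \cite{CB}.

A subscript $j$ indicates that an object of Section 4 is attached to $z_j$. Put
\[
\bar\psi=M\sum_jK_j-\E K.
\]
\begin{Def}\label{adm}
Initial data are admissible if they satisfy the constraints and the gauge condition, $\phi_i(0)=\bar\phi_i(0)$, and at $t=0$
\[
\max_i\|U_i-\bar U_i\|_{(k)}+\sum_{l\le k}\|(\ep\nabla)^l\D(\psi-\bar\psi)\|_{L^4}\le N^{\delta_0}\sigma.
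\]
\end{Def}

\section{Stability of One Body in a Given Metric}
In this section the geodesic is fixed. We use the local norm $|a|_\loc^2=\ep^{-3}\int\jp\eta^{-10}|a|^2dx$.

\subsection{Decomposition of the Solution}
Let $\alpha$, $\mathsf b$ and $\gamma$ be the lapse, shift and spatial metric of $g$, and write $\sqrt\gamma=(\det\gamma)^{1/2}$. Gradients are taken for the product $(\cdot,\cdot)=(m_0\ep^3)^{-1}\int\jp{\cdot,\cdot}dx$. The matter equation is $\ep\pa_tU=\mathbb JH[c(g)]'(U)$, where $\mathbb J(a,b)=(b,-a)$ and
\[
H[c(g)](U)=\frac1{m_0\ep^3}\int\frac{\alpha|\pi|^2}{2\sqrt\gamma}+\ep\jp{\pi,\mathsf b\cdot\nabla\phi}+\alpha\sqrt\gamma\Big(\frac{\ep^2}2\gamma^{ab}\jp{\pa_a\phi,\pa_b\phi}+V(\phi)\Big)dx.
\]
This is linear in the list of coefficients $c(g)=(\alpha/\sqrt\gamma,\mathsf b,\alpha\sqrt\gamma\gamma^{ab},\alpha\sqrt\gamma)$, and
\begin{equation}\label{dH}
H[c'(\bar g)k](\bar U)=-\tfrac12\int\bar T^{\mu\nu}k_{\mu\nu}\sqrt{|\bar g|}\,dx.
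\end{equation}
For $m\in\mathbb R^4$ let $A_m=im^0+\ep m^a\pa_a$. We consider solutions of
\begin{equation}\label{mod}
\ep\pa_tU=\mathbb JH[c(\bar g)+e]'(U)+A_{m(t)}U+\ep\rr,\qquad(\phi-\bar\phi,A_{m'}\bar\phi)=0\quad\text{for all }m'\in\mathbb R^4.
\end{equation}
By Lemma \ref{body}(a), $\bar U$ is a solution with $e=0$, $m=0$ and $\rr=O_S(\ep^2)$. Now let $U$ solve the matter equation in a metric $g$, with $\phi(0)=\bar\phi(0)$. While it is close to a translated and rotated $\bar U$, the implicit function theorem gives unique $C^1$ functions $\xi,\theta$, vanishing at $t=0$, for which $e^{-i\theta}U(t,\cdot+\xi)=\bar U+u$ solves \eqref{mod}, with
\begin{equation}\label{true}
e=c(g)(t,\cdot+\xi)-c(\bar g),\qquad m=(-\ep\dot\theta,\dot\xi),\qquad\rr=0.
\end{equation}

Choose a smooth field $Y=\pa_t+Y^a\pa_a$ which is timelike for $\bar g$ everywhere and proportional to $\pa_\tau$ on the support of $\chi$. Let $\Omega=\omega|\bar g(Y,Y)|^{1/2}$ and
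\[
F(U)=H[c(\bar g)](U)+(\pi,\ep Y^a\pa_a\phi-i\Omega\phi),\qquad\mathsf DU=(Y\phi,Y\pi+\pi\pa_aY^a)-i\ep^{-1}\Omega U.
\]
Then \eqref{mod} reads $\ep\mathsf DU=\mathbb J(F+H[e])'(U)+A_mU+\ep\rr$. Since $\Omega-\omega Y\tau=O(|y|^2)$, we have
\begin{equation}\label{crit}
\mathsf D\bar U=O_S(1),\qquad F'(\bar U)=O_S(\ep).
\end{equation}
Let $\mathcal Q(U)=(\pi,i\phi)$ be the charge.

\begin{lem}\label{coer}
If the first component of $W$ is orthogonal to all $A_m\bar\phi$, then
\[
(F''(\bar U)W,W)\ge c\|W\|^2-C(\mathcal Q'(\bar U),W)^2.
\]
\end{lem}
\begin{proof}
This is the argument of \cite{GSS,St1}. A quadratic partition of unity at distance $\ep^{1/2}$ from $\bar X$ costs $o(1)\|W\|^2$. In the outer region we may replace $V$ by $\frac12|\phi|^2$, and the form is positive definite because $\Omega^2<|\bar g(Y,Y)|$. In the inner region we freeze the coefficients. Then $\bar U$ becomes an exact soliton $\bar U_\omega$, which is a critical point of $F$. Complete the square in $\pi$ and substitute $\phi=e^{i\omega\tau/\ep}\varphi(y/\ep)$, where $\tau$ and $y$ are now affine. What remains is a positive multiple of $\int\frac12|\nabla\varphi|^2-\frac12\omega^2|\varphi|^2+V(\varphi)$, whose Hessian is $L_+\oplus L_-$.

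So $F''$ is a compact perturbation of a positive definite form, it has one negative direction, and its kernel consists of the $A_m\bar U_\omega$. Differentiating in $\omega$ shows that $F''\pa_\omega\bar U_\omega$ is a positive multiple of $\mathcal Q'(\bar U_\omega)$. By \eqref{slope}, $\pa_\omega\bar U_\omega$ is a negative direction. Hence $F''$ is nonnegative on the orthogonal complement of $\mathcal Q'$ and vanishes there only on its kernel. The orthogonality conditions exclude the kernel.
\end{proof}

\subsection{Energy Estimates}
We compare two solutions, of which only the first has to be within $\ep$ of $\bar U$.

\begin{prop}\label{comp}
For $a=1,2$, let $(U_a,e_a,m_a,\rr_a)$ be regular solutions of \eqref{mod}. Assume that $\Gamma=1+\|\pa e_1\|_\infty+\|\pa e_2\|_\infty$ has bounded time integral, that $\|\phi_2\|_\infty\les1$, and that $\|U_2-\bar U\|+\|e_2\|_\infty$ is small. Assume also
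\[
\varsigma:=\sup_t\big(\|U_1-\bar U\|_{(1)}+|m_1|+\|e_1\|_\infty+\ep\|\nabla e_1\|_\infty\big)\le\ep,\qquad\|\rr_1\|\les\vartheta:=\ep^2+\varsigma/\ep.
\]
Let $(W,e,m,\rr)$ be the second solution minus the first. Then
\[
\|W(t)\|+|m(t)|\les\mathfrak a(t):=\varsigma+\|W(0)\|+|e(0)|_\loc+\sup\|\rr\|+\int_0^t\mathfrak n\,dt',
\]
where $\mathfrak n=|e|_\loc+|Ye|_\loc+|H[\nabla e](\bar U)|+\vartheta(\|e\|_\infty+\ep\|\pa e\|_\infty)$.
\end{prop}
\begin{proof}
Since $|Y\jp\eta|\les\jp\eta$, integration along $Y$ gives $|e|_\loc\les\mathfrak a$. Differentiating the orthogonality conditions for $W$ gives a uniformly invertible linear system for $m$, with right side $O(\|W\|+|e|_\loc+\ep\|\rr\|)$. Thus
\begin{equation}\label{mbound}
|m|\les\|W\|+\mathfrak a.
\end{equation}
Put $F_a=F+H[e_a]$, $\mathsf D_1=\mathsf D-\ep^{-1}A_{m_1}$ and
\[
\mathcal R=F_2(U_2)-F_2(U_1)-(F_1'(U_1),W).
\]
For a functional $\mathcal F$ define $\dot{\mathcal F}$ by $\frac d{dt}\mathcal F(U)=\dot{\mathcal F}(U)+(\mathcal F'(U),\mathsf D_1U)$. For the functionals considered here, the factor $\ep^{-1}$ in $\mathsf D_1$ drops out by phase invariance. So $\dot{\mathcal F}$ is the integral of a multiple of $V(\phi)$ plus a quadratic form in $(\phi,\ep\nabla\phi,\pi)$. Its coefficients are bounded by those of $\mathcal F$ and their derivatives along $Y-m_1^a\pa_a$. Direct differentiation gives $\frac d{dt}\mathcal R=I_1+I_2+I_3$, with
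\begin{align*}
I_1&=\dot F_2(U_2)-\dot F_2(U_1)-(\dot F_1'(U_1),W),\\
I_2&=(F_2'(U_2)-F_2'(U_1)-F_1''(U_1)W,\ \mathsf D_1U_1),\\
I_3&=(F_2'(U_2)-F_1'(U_1),\ \mathsf D_1W).
\end{align*}
Write $F_2=F_1+H[e]$. By \eqref{crit}, $\mathsf D_1U_1$ is the sum of $O_S(1)$ and a term of norm $O(\vartheta)$. Taylor's formula and the Sobolev inequality give
\[
|I_1|+|I_2|\les\Gamma\|W\|^2+\mathfrak n\|W\|.
\]
Next, $\ep\mathsf D_1W=\mathbb J(F_2'(U_2)-F_1'(U_1))+A_mU_2+\ep\rr$. The first term does not contribute to $I_3$, and the last contributes $O(\mathfrak a(\|W\|+\mathfrak a))$. For the middle term we use $(\mathcal F'(U),A_mU)=-\ep m^a(\pa_a\mathcal F)(U)$, where $\pa_a$ acts on the coefficients. Its contribution is
\[
-m^a\big((\pa_aF_2)(U_2)-(\pa_aF_1)(U_1)\big)-\ep^{-1}(F_1'(U_1),A_mW).
\]
The bracket is $O(\Gamma\|W\|+\mathfrak n)$. By \eqref{crit} and $\varsigma\le\ep$ we have $\|\mathbb JF_1'(U_1)\|\les\ep$, so the last term is $O(|m|\|W\|)$. With \eqref{mbound} we obtain
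\begin{equation}\label{dR}
\tfrac d{dt}\mathcal R\les\Gamma(\|W\|+\mathfrak a)^2+\mathfrak n(\|W\|+\mathfrak a).
\end{equation}
On the other hand $\mathcal R=\frac12(F''(\bar U)W,W)+o(1)\|W\|^2+O(\mathfrak a\|W\|)$. Only $\rr_a$ changes the charge of $U_a$. Hence $|\frac d{dt}(\mathcal Q(U_2)-\mathcal Q(U_1))|\les\|\rr\|+\|W\|$, and
\[
|(\mathcal Q'(\bar U),W)|\les o(1)\|W\|+\mathfrak a+\int_0^t\|W\|.
\]
The proposition follows from Lemma \ref{coer}, \eqref{dR} and Gronwall's inequality.
\end{proof}

\subsection{Local Energy Decay and the Linear Response}
Higher derivatives are controlled by an estimate of Morawetz type \cite{Mo}, which says that high frequencies leave the body quickly.

\begin{lem}\label{mor}
Let $|\psi|+|\xi|+|\dot\xi|\le\ep^{1/4}$ and $\|\pa\psi\|_{L^1L^\infty}\les1$, and put $\varpi=\jp{(x-\bar X-\xi)/\ep}^{-9/8}$. If $\ep^2g^{\mu\nu}\pa_\mu\pa_\nu\varphi-\varphi=f_1+\ep f_2$, then $\mathfrak e=|\varphi|^2+|\ep\pa\varphi|^2$ satisfies
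\[
\sup_t\int\mathfrak e+\frac1\ep\iint\varpi\mathfrak e\les\int\mathfrak e(0)+\frac1\ep\iint\big(\varpi|\varphi|^2+\varpi^{-1}|f_1|^2\big)+\|f_2\|^2_{L^1L^2}.
\]
\end{lem}
\begin{proof}
Let $A(\tilde\eta)=\jp{\tilde\eta}-\frac12\jp{\tilde\eta}^{7/8}$, whose Hessian is at least $\frac1{20}\jp{\tilde\eta}^{-9/8}$. Evaluate its derivatives at $\tilde\eta=y(t,x-\xi)/\ep$, and use the multiplier
\[
\chi A_a\pa_{y^a}\varphi+b\varphi,\qquad b=\ep^{-1}\chi\big(\tfrac12\Delta A-\tfrac1{40}\jp{\tilde\eta}^{-9/8}\big).
\]
The current is the Klein--Gordon stress tensor contracted with $\chi A_a\pa_{y^a}$, plus $\ep^2b\jp{\varphi,\pa\varphi}$. It is $O(\mathfrak e)$. The main part of its divergence is
\[
\ep^{-1}\Big(A_{ab}\jp{\ep\pa_a\varphi,\ep\pa_b\varphi}+\tfrac1{40}\jp{\tilde\eta}^{-9/8}\big(|\ep\pa_\tau\varphi|^2-|\ep\nabla_y\varphi|^2-|\varphi|^2\big)\Big)\ge\ep^{-1}\varpi(c\,\mathfrak e-C|\varphi|^2).
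\]
The other terms are bounded by
\[
\ep^{-1}\jp{\tilde\eta}^{-2}|\varphi|\mathfrak e^{1/2}+\ep^{-3/4}\jp{\tilde\eta}^{-1}\mathfrak e+(1+|\pa\psi|)\mathfrak e+\ep^{-1}|f_1+\ep f_2|\mathfrak e^{1/2}.
\]
As $|\tilde\eta|\les\ep^{-1}$, the second of these is $O(\ep^{1/8})\ep^{-1}\varpi\mathfrak e$. Combine this with the usual energy inequality, and use Cauchy--Schwarz and Gronwall.
\end{proof}

For a smooth tensor $\kappa$, define the linear response $(v[\kappa],m[\kappa])$ by
\[
\ep\pa_tv=\mathbb JH[c(\bar g)]''(\bar U)v+\mathbb JH[c'(\bar g)\kappa]'(\bar U)+A_m\bar U,\qquad v(0)=0,
\]
where $m$ is chosen so that the first component of $v$ is orthogonal to all $A_{m'}\bar\phi$. This expresses $m$ through pairings of $v$ and $\kappa$ with $O_S(1)$ functions, so the linear problem has a unique smooth solution.

\begin{cor}\label{resp}
We have
\[
\sup_t(\|v\|+|m|)\les|\kappa(0)|_\loc+\ep^2\|(\kappa,\ep\pa\kappa)\|_\infty+\int_0^T|\kappa|_\loc+|Y\kappa|_\loc+\Big|\int\bar T^{\mu\nu}\nabla\kappa_{\mu\nu}\sqrt{|\bar g|}dx\Big|\,dt.
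\]
If the right side and all $(\ep\pa)^l\kappa$ are $O(1)$, then $\|v\|_{(k)}\les\ep^{-1/2}$. In particular $\|v\|_{(1)}\prec\|v\|+\sigma$.
\end{cor}
\begin{proof}
Apply Proposition \ref{comp} to $\bar U$ and $\bar U+\lambda v$, for which $\rr=O(\lambda^2)$. Let $\lambda\to0$ and use \eqref{dH}. This gives the first claim.

The formula for $m$ and the equation give $\ep\dot m=O(1)$. Hence the first component $\varphi$ of $v$ solves $\ep^2\Box_{\bar g}\varphi-V''(\bar\phi)\varphi=f_0$ with $|(\ep\nabla)^lf_0|\les\jp\eta^{-10}$. Apply Lemma \ref{mor} to $(\ep\nabla)^l\varphi$, $l\le k$. The first order terms and the commutators with $\bar g$ go into $\ep f_2$ and are removed by Gronwall's inequality. The source and the potential $V''(\bar\phi)-1$ go into $f_1$. The weighted terms on the right contain at most $k$ derivatives of $\varphi$, while the left side controls $k+1$. Interpolation on cubes of side $\ep$ gives $\|v\|_{(k)}^2\les\ep^{-1}(1+\sup\|v\|^2)$. The last claim is interpolation.
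\end{proof}

\section{Estimates for the Random Configuration}
The events in this section depend only on $z_1,\dots,z_N$. Put
\[
\varrho=M\sum_j\bar r_j^{-3},\qquad\bar r_{ij}(t)=\ep+|\bar X_i(t)-\bar X_j(t)|.
\]
Note that $\varrho\gtrsim1$, and that $|\bar r_j^{-p}|_\loc\les\bar r_{ij}^{-p}$ for $p\le3$ in the local norm of body $i$.

\subsection{Encounters}
For $i\ne j$ let $I_{ij}(R)$ be the time during which $|\bar X_i-\bar X_j|\le R$, and put
\[
k_{ij}=M\int_0^T\bar r_{ij}^{-2}dt,\qquad k_i=\max_{j\ne i}k_{ij},\qquad k^*_{ij}=k_{ij}+sI_{ij}(4\ell)\les s.
\]
If $X_i$ and $X_j$ are any curves within $\ell$ of $\bar X_i$ and $\bar X_j$, then
\begin{equation}\label{kstar}
M\int_0^T(\ep+|X_i-X_j|)^{-2}dt\les k^*_{ij}.
\end{equation}
We call $i$ slow if $k_i>\ep N^{-\delta}$.

For a time $t_*$, corresponding to proper time $\tau_*$ on the $i$-th geodesic, consider the three approximate boosts
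\[
B=\chi(y)\big((\tau-\tau_*)\pa_{y^a}+y^a\pa_\tau\big),\qquad|B|\les|t-t_*|+|x-\bar X_i(t)|.
\]
Their deformation tensors vanish on the geodesic; compare \cite{Ha}. Define
\[
\bar{\mathcal J}_i(t_*)=\int_0^{t_*}\!\!\int\bar T_i^{\mu\nu}B^\lambda\pa_\lambda\bar\psi_{\mu\nu}\sqrt{|\bar g|}\,dx\,dt.
\]

\begin{lem}\label{rand}
With probability tending to one the following hold.
\begin{itemize}
\item[(a)] $\#\{j:\bar r_j(t,x)\le R\}\les L+NR^3$ for all $t,x,R$. Hence $\varrho\les Lq$ and $M\sum\bar r_j^{-2}\les1$.
\item[(b)] For any finitely many given functions $a(t,x;z)$ with $|(\ep\pa)^la|\les\bar r^{-p}$, the derivatives $(\ep\pa)^l(M\sum a_j-\E a)$, $l\le2k$, are $O(L\sigma)$ if $p=1$ and $O(Ls)$ if $p=2$.
\item[(c)] The number of slow bodies is $\prec q^2N^{4\delta}$, and $M\sum k_i^2\prec\sigma^2$.
\item[(d)] If $i$ is not slow, then $\sum_{j\ne i}M\int_J\bar r_{ij}^{-3}dt\les L|J|$ for every window $J$.
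\item[(e)] For every $i$ and every set $\mathcal A$ of at most $2n$ indices,
\[
\sum_{j\in\mathcal A}\int_0^T\frac\ep{\bar r_{ij}}dt\les L,\qquad\sum_{j\in\mathcal A\setminus\{i\}}k^*_{ij}\les L\max_{j\in\mathcal A\setminus\{i\}}k^*_{ij}+\ep N^{-\delta}.
\]
\item[(f)] The graph in which $i,j$ are joined when $k^*_{ij}>\ep N^{-\delta}$ has components of size at most three.
\item[(g)] For every $i$, $\sup_t\big(\|v_i[\bar\psi]\|_{(1)}+|m_i[\bar\psi]|+|\bar{\mathcal J}_i|\big)\prec\sigma+k_i$.
\end{itemize}
\end{lem}
\begin{proof}
Part (a) is Chernoff's inequality. Part (b) is Bernstein's inequality, with $(a,b^2)=(\ep s,\sigma^2)$ for $p=1$ and $(a,b^2)=(s,\ep s)$ for $p=2$.

For the rest we condition on $z_i$. The geodesic flow is bi-Lipschitz, so the phase space distance of the two geodesics stays comparable to its initial value $d$. If $d\ge CR$, the relative velocity is comparable to $d$ whenever the positions are within $R$, and the relative acceleration is $O(d)$. Thus $I_{ij}(R)\les R/d$. As $\mu_t$ has bounded density, $\E[I_{ij}(R);d\le d_0]\les R^3\min(1,d_0^3)$. Markov's inequality gives
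\[
\mathbb P(I_{ij}(R)>x)\les\min(R^3x^{-1},R^6x^{-4}).
\]
So $I_{ij}(R)$ is $O(R^2)$ in $L^2$ and $O(R^{3/2})$ in $L^{4,\infty}$. Summing over dyadic $R\ge\ep$,
\begin{equation}\label{weak}
\|k_{ij}\|_{L^2}\les ML,\quad\|k_{ij}\|_{L^{4,\infty}}\les s\ep^{3/2},\quad\|k_{ij}^*\|_{L^{4,\infty}}\les s\ell^{3/2},\quad\Big\|\int\frac\ep{\bar r_{ij}}dt\Big\|_{L^{4,\infty}}\les\ep.
\end{equation}
The expected number of pairs with $k_{ij}>\ep N^{-\delta}$ is $\les N^2s^4\ep^2N^{4\delta}=q^2N^{4\delta}$, and $\E k_i^2\les NM^2L^2$. This gives (c).

For (d), apply Chernoff's inequality to the summands restricted to the event $k_{ij}\le\ep N^{-\delta}$. They are at most $N^{-\delta}$ and have mean $O(ML|J|)$.

For (e), let $a_{ij}$ be either of the two summands and let $A$ bound its $L^{4,\infty}$ norm. By Chernoff's inequality, $\#\{j:a_{ij}>x\}\les L+NA^4x^{-4}$ for all dyadic $x\ge A$. Integrating in $x$,
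\[
\sum_{j\in\mathcal A\setminus\{i\}}a_{ij}\les L\max_{j\in\mathcal A\setminus\{i\}}a_{ij}+n^{3/4}N^{1/4}A.
\]
By \eqref{weak} the last term is $\lap(q^5\ep)^{1/4}$ in the first case and $\lap\ep(q^5\ep)^{3/4}$ in the second.

For (f), the conditional probability $p$ of an edge satisfies $Np\lap Ns^{10}\ep^{-4}=q^9\ep^3\ll\ep$. The expected number of trees with four vertices is $\les N(Np)^3\ll1$.

For (g), Corollary \ref{resp} bounds the contribution of $MK_j$, $j\ne i$, to $(v_i,m_i)$ by $Ck_{ij}$. Here we use $M/\bar r_{ij}(0)\les k_{ij}$. The same bound is clear for $\bar{\mathcal J}_i$. The contribution of $M(K_i-\E K)$ is $O(M/\ep)=O(\sigma)$, by Lemma \ref{body}(d) and $|YK|\les\bar r^{-1}$. Truncate the independent terms to $k_{ij}\le x$, with $x\ge\sigma$ dyadic. This changes the mean of their sum by at most $CNx^{-1}\E k_{ij}^2\les L^2\sigma$. Bernstein's inequality bounds the centered truncated sum by $C(L^2\sigma+Lx)$. This is uniform in $t$, since the terms have polynomial Lipschitz bounds by Corollary \ref{resp}. Now take $x\approx\sigma+k_i$ and use the last claim of that corollary.
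\end{proof}

\subsection{Waves Among the Bodies}
If $Ph=0$, then $\D h$ solves a linear system with principal part $\bar g^{\mu\nu}\pa_\mu\pa_\nu$ and smooth coefficients. By a free wave $z$ we mean a solution of this system, or of $P^*z=0$. We let $\|z\|$ be the $L^2\times H^{-1}$ norm of its data. Let $\Pi_\mu$ be a smooth projection to spatial frequencies $\les\mu$, and put $\Pi=\Pi_\lambda$ with $\lambda=N^{\delta_0}/\ep$.

\begin{lem}\label{free}
Free waves satisfy the following estimates, the last one with probability tending to one.
\begin{itemize}
\item[(a)] $\|\Pi_\mu z\|_{L^2L^\infty}\les L\mu\|z\|$ for $1\le\mu\le N$.
\item[(b)] For any set $\mathcal A$ of indices, put $\nu_i(t)=\sum_{j\in\mathcal A}\ep/\bar r_{ij}$. For $|x|$ less than a small constant,
\[
\sum_{i\in\mathcal A}\int_0^T|\Pi z(t,\bar X_i+x)|^2\nu_i^{-1}dt\prec\ep^{-2}\|z\|^2.
\]
\item[(c)] $\int_J\int\varrho|\Pi z|^2dx\,dt\les L|J|\,\|z\|^2$ for every window $J$.
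\end{itemize}
\end{lem}
\begin{proof}
Locally in space and time, and modulo a smoothing operator, $z$ is a sum of two Lax integrals $\int e^{i\varphi_\pm(p,\zeta)}a_\pm(p,\zeta)\hat f_\pm(\zeta)d\zeta$ with symbols of order zero and $\|f_\pm\|_{L^2}\les\|z\|$. Let $\mathcal T_\mu$ be such an operator restricted smoothly to $|\zeta|\approx\mu$. Stationary phase in $\zeta/|\zeta|$ and integration by parts in $|\zeta|$ give the standard bound
\[
|\mathcal T_\mu\mathcal T_\mu^*(p,p')|\les\mu^3(1+\mu|p-p'|)^{-1}\big(1+\mu\,\mathrm{dist}(p',C_p)\big)^{-4},
\]
where $C_p$ is the light cone of $p$; see \cite{So}. The pieces with $|\zeta|\ge C\mu$ are negligible after applying $\Pi_\mu$. Young's inequality in time and summation over the dyadic pieces give (a).

The curves $(t,\bar X_j+x)$ are uniformly timelike and cross each light cone transversally. If $p=(t,\bar X_i+x)$ and $\mu\les\lambda$, the integral of the kernel along the $j$-th curve is therefore
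\[
\les\mu^2(1+\mu|\bar X_i(t)-\bar X_j(t)|)^{-1}\les\lambda^2\ep/\bar r_{ij}(t).
\]
Schur's test gives (b).

For (c), data of frequency above $N^{10}$ contribute a negligible amount, by the energy estimate in $H^{-1}\times H^{-2}$. On the remaining space, of dimension $N^C$, consider the independent quadratic forms $A_j(z)=M\int_J\int\bar r_j^{-3}|\Pi z|^2$. By (a), $\|A_j\|\les ML^3\lambda^2\prec s$. Since $\E\bar r^{-3}\les L$, the sum of their means is $O(L|J|)$. Apply Chernoff's inequality.
\end{proof}
Estimates related to (c), for the Fourier extension operator with random weights, are proved in \cite{Mu}. We now pass to inhomogeneous equations. We write $L^2_\varrho$ and $L^2_{1/\varrho}$ for the weighted spaces on $\T$, and
\[
\bar a_i=\int\Big(\int\bar r_i^{-3}|\D h|^2dx\Big)^{1/2}dt.
\]

\begin{lem}\label{wave}
Let $h$ be defined on $[0,T_*]$, with $\D h$ and $Ph$ bounded by $N^{10}$ in $H^{k-1}_\ep$. Suppose that $Ph=f_0+f_1+f_2$, where
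\[
\|f_0(t)\|_{L^2_{1/\varrho}}\le Ae^{\Lambda t},\qquad\|\D h(0)\|_{L^2}+\|f_1\|_{L^2L^2_{1/\varrho}}+\ep^{-1}\|f_2\|_{L^2L^1}\prec\sigma.
\]
Then
\begin{equation}\label{causal}
\int_0^t\|\D h\|_{L^2_\varrho}dt'\les L\Lambda^{-2}Ae^{\Lambda t}+N^{C\delta_0}\sigma.
\end{equation}
If $A\prec\sigma$, then for every set $\mathcal A$ of at most $n$ indices
\begin{equation}\label{hest}
\|\D h\|_{L^\infty L^2}+\|h\|_{L^2L^\infty}+\ep\|\D h\|_{L^2L^\infty}\prec\sigma,\qquad\sum_{i\in\mathcal A}\bar a_i^2\prec s.
\end{equation}
\end{lem}
\begin{proof}
By the choice of $k$ and $\lambda$, we may apply $\Pi$ to the source and to $\D h$, with errors $O(N^{-10})$. Let $\Theta(t)$ be the propagator of $P$ from time zero in $H^1\times L^2$, and write the solution as $\Theta(t)d(t)$. By Duhamel's formula, $\|d(t)-d(t')\|$ is controlled by the pairings on $[t',t]$ of the source with free waves of $P^*$ of norm one.

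Suppose first that $f_0=0$. By Lemma \ref{free}(a),(c) and duality, the squares of the increments of $d$ over disjoint intervals have sum $\prec\sigma^2$. We use the Rademacher--Menshov decomposition. Let $t_p$ be the largest multiple of $2^{-p}T$ not exceeding $t$. Up to a negligible error,
\[
d(t)=d(0)+\sum_{p\le CL}\big(d(t_{p+1})-d(t_p)\big).
\]
Each summand is a step function whose nonzero values are increments of $d$ over disjoint intervals. So every estimate for free waves in an $L^2_t$ norm holds for our solution, with $\|z\|$ replaced by a quantity $\prec\sigma$. Lemma \ref{free}(c) gives \eqref{causal}. Part (a), applied also to the dyadic pieces of $h$, gives the first bound in \eqref{hest}. For the second, integrate (b) against $(\ep+|x|)^{-3}dx$, and use Cauchy--Schwarz with $\int\nu_idt\les L$ from Lemma \ref{rand}(e). The region where $|x|$ is not small contributes $\prec n\sigma^2\ll s$. This proves \eqref{hest} in general, since $f_0$ can be included in $f_1$ when $A\prec\sigma$.

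It remains to prove \eqref{causal} for the source $f_0$ with zero data. Let $t_J$ be the left end of a window $J$. The dual of Lemma \ref{free}(c), summed over the earlier windows, gives $\|d(t_J)\|\les L^{1/2}\Lambda^{-1}Ae^{\Lambda t_J}$. By (c), this part of the solution has norm $\les|J|^{1/2}L\Lambda^{-1}Ae^{\Lambda t_J}$ in $L^2(J;L^2_\varrho)$. To $d(t)-d(t_J)$ we apply the dyadic decomposition inside $J$, using (c) twice. The result is
\[
\les L\cdot L|J|\cdot|J|^{1/2}Ae^{\Lambda t_J}\les|J|^{1/2}Ae^{\Lambda t_J},
\]
which is smaller. Multiply by $|J|^{1/2}$ and sum over the windows.
\end{proof}

\section{Proof of the Main Theorem}
We work on the events of Section 7 and take admissible data.

\subsection{Bootstrap Argument}
Define $\xi_i,\theta_i,u_i$ as in Section 6.1, and put $r_i=\ep+|x-X_i|$, $\eta_i=(x-X_i)/\ep$ and
\[
w_i(t)=\sup_{t'\le t}\big(\|u_i\|+|\dot\xi_i|+\ep|\dot\theta_i|\big),\qquad\psi^c=M\sum_jK_j^{\xi_j}-\E K,\qquad h=\psi-\psi^c.
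\]
In pointwise formulas, $|u_i|$ is evaluated at $x-\xi_i$. By Lemma \ref{shift} and Definition \ref{adm},
\begin{equation}\label{h0}
\|\D h(0)\|_{L^4}+\|\psi(0)\|_\infty+w_i(0)\prec\sigma.
\end{equation}
With $\Phi_i=(\phi_i,\ep\pa\phi_i)$, the higher norms are $\mathcal M_l=\sup_t\|\D\psi\|_{H^l_\ep}$ and $\mathcal N=(M\sum\mathcal N_i^2)^{1/2}$, where
\[
\mathcal N_i^2=\ep^{-3}\sum_{l\le k}\Big(\sup_t\|(\ep\nabla)^l\Phi_i\|_{L^2}^2+\frac1\ep\iint\jp{\eta_i}^{-9/8}|(\ep\nabla)^l\Phi_i|^2\Big).
\]
We assume that on $[0,T_*]$
\begin{gather}
\mathcal N+\mathcal M_k\le N^2,\label{B1}\\
\Big(M\sum w_i^2\Big)^{1/2}+\ep\max_iw_i+\|\D h\|_{L^\infty L^2}+\|h\|_{L^2L^\infty}+\ep\|\D h\|_{L^2L^\infty}\le N^\delta\sigma,\label{B2}\\
\max_i\xi_i^*\le\ell,\qquad\text{the $(n+1)$-st largest of the $\xi_i^*$ is at most }\ep.\label{B3}
\end{gather}
All these quantities are continuous in $T_*$, and the bounds hold for small $T_*$. We shall improve each of them.

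Call $i$ bad if it is slow or if $\xi_i^*(T_*)>\ep$, and good otherwise. There are at most $2n$ bad bodies. For good ones $r_i\approx\bar r_i$. Interpolation with \eqref{B1} gives
\begin{equation}\label{interp}
\|u_i\|_{(4)}\prec w_i+\sigma\lap\sqrt s,\qquad\|\D h\|_{H^2_\ep}\lap\sigma.
\end{equation}
By Lemmas \ref{shift} and \ref{rand}(a),(b), and since $n\ep s\ll\sigma$,
\begin{equation}\label{psic}
|\psi^c|\les L\sigma+M\sum_{\rm good}\xi_j^*\bar r_j^{-2},\quad|\pa\psi^c|\les Ls+M\sum_{\rm bad}(r_j^{-2}+\bar r_j^{-2}),\quad|\pa^2\psi^c|\les M\sum_jr_j^{-3}.
\end{equation}
In the first sum, $O(L)$ terms have $\bar r_j\le N^{-1/3}$, and each is at most $\ep s$. By H\"older's inequality and \eqref{B2}, the others contribute $\les L(M\sum_{\rm good}\xi_j^{*3})^{1/3}\lap\ep s^{1/3}$. The second sum is $O(ns)$ in $L^\infty$ and $O(ns\ep^{3/4})$ in $L^4$. Finally, \eqref{interp} gives $|h|+\ep|\pa h|\lap\sigma\ep^{-1/2}\le s$. Therefore
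\begin{equation}\label{psi}
\|\psi\|_{L^2L^\infty}\lap\ep s^{1/3},\qquad\|\pa\psi\|_{L^2L^\infty}\lap\sqrt s,\qquad\|(\psi,\ep\pa\psi)\|_\infty+\|\pa\psi^c\|_{L^\infty L^4}\lap s.
\end{equation}
In particular $\Gamma=1+\|\pa\psi\|_\infty$ has bounded integral, and the results of Section 6 apply to every body. We also record the Taylor estimate
\begin{equation}\label{taylor}
|T[\phi_i]-\bar T_i(t,x-\xi_i)|\les\ep^{-3}\jp{\eta_i}^{-10}(|u_i|+|\psi|+|\xi_i|)+\ep^{-3}|u_i|^2,
\end{equation}
which holds for $S$ as well.

\subsection{Estimates of Higher Sobolev Norms}
\begin{prop}\label{high}
$\mathcal N+\mathcal M_k\le N$.
\end{prop}
\begin{proof}
Divide $\T$ into cubes $C$ of side comparable to $\ep$, and use Moser's inequalities on each. On $C$,
\[
|\Phi_i|+|\ep\nabla\Phi_i|\les p_i(C):=\jp{\eta_i}^{-10}+\tilde u_i(C),
\]
where $\sum_C\tilde u_i(C)^2\les\|u_i\|_{(4)}^2$. By \eqref{B2} and \eqref{interp},
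\begin{equation}\label{dens}
\sum_i\sup_t\sum_C\tilde u_i(C)^2\lap1,\qquad\tilde u_i^4\lap s^2\ll\ep,\qquad q\sum_i\jp{\eta_i}^{-10}\les\varrho+qn\lap q^3.
\end{equation}

\emph{The scalar fields.} Divide \eqref{KG} by $g^{00}$, apply $(\ep\nabla)^l$ with $l\le k$, and multiply back. Then $\varphi=(\ep\nabla)^l\phi_i$ solves the equation of Lemma \ref{mor}. Since $V'(\phi)-\phi$ vanishes to fifth order, the right side is bounded in $L^2(C)$ by a multiple of
\[
(\jp{\eta_i}^{-10}+\ep)\|\phi_i\|_{H^k_\ep(C)}+\ep\Gamma\|\Phi_i\|_{H^k_\ep(C)}+\ep p_i(C)\|(1,\nabla g)\|_{H^{k-1}_\ep(C)}.
\]
Put the terms with the factor $\jp{\eta_i}^{-10}$ into $f_1$ and the others into $\ep f_2$. Absorb the weighted norms of $\phi_i$ by interpolation, as in Corollary \ref{resp}, and use Gronwall's inequality. Summing over $i$ with \eqref{dens} gives
\begin{equation}\label{H1}
\mathcal N\lap\ep^{-1/2}+(\ep q^3+q)^{1/2}(1+\mathcal M_{k-1})\les\ep^{-1/2}+q^{1/2}\mathcal M_{k-1}.
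\end{equation}

\emph{The source.} On each cube,
\[
\|S\|_{H^k_\ep(C)}\les q\sum_i\big(p_i\|\Phi_i\|_{H^k_\ep(C)}+p_i^2\|g\|_{H^k_\ep(C)}\big).
\]
Accordingly we split $(\ep\nabla)^lS=S'+S''$ for $l\le k$, where $S''$ accounts for the terms $\tilde u_i\|\Phi_i\|$. Cauchy--Schwarz and \eqref{dens} give
\[
\|S'\|_{L^2L^2}\lap(\ep q^3)^{1/2}\mathcal N+q^3(1+\ep\mathcal M_{k-1}),\qquad\|S''\|_{L^\infty L^2}\lap q^{1/2}\mathcal N,\qquad\|S''\|_{L^\infty L^1}\lap\sigma\mathcal N.
\]
The same holds for $(\bar g^{00}/g^{00})S$. As $\ep q^3\ll1$, the usual energy estimate in the metric $g$ yields
\begin{equation}\label{H2}
\mathcal M_k\lap q^3+q^{1/2}\mathcal N.
\end{equation}

\emph{One derivative lower.} Now use the energy estimate for $P$ in \eqref{red}, commuted with $(\ep\nabla)^l$, $l\le k-1$. By \eqref{psi}, the quadratic terms contribute $\lap s^{1/3}\mathcal M_k$. Split the source at frequency $\mu=\ep^{-5/4}$. For the high part the spare derivative gains $\ep^{1/4}$. For the low part of $S''$, the dual of Lemma \ref{free}(a) gives $\lap\mu\sigma\mathcal N=q^{1/2}\ep^{1/4}\mathcal N$. Since $s^{1/3}\le\ep^{1/4}$ and $q\ep^{1/2}\le\ep^{1/4}$, we obtain with \eqref{H2}
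\[
\mathcal M_{k-1}\lap q^3+q^{1/2}\ep^{1/4}\mathcal N.
\]
Insert this into \eqref{H1}. As $q\ep^{1/4}\ll1$, we get $\mathcal N\lap\ep^{-1/2}+q^{7/2}$, and \eqref{H2} completes the proof.
\end{proof}

\subsection{Estimates of the Metric and of the Good Bodies}
\begin{prop}\label{mean}
The left side of \eqref{B2} is $\prec\sigma$, and \eqref{hest} holds. Moreover $Ph$ is the sum of a term which is $\prec q^{1/2}\sigma$ in $L^2L^2$ and a term which is $\prec\sigma^2$ in $L^\infty L^1$.
\end{prop}
\begin{proof}
Put
\[
\mathcal W(t)=\Big(M\sum_{\rm good}w_i(t)^2\Big)^{1/2}+\sup_{t'\le t}\|h\|_{L^2_\varrho},\qquad A=\sup_te^{-\Lambda t}\mathcal W(t).
\]
Then
\begin{equation}\label{xiA}
\Big(M\sum_{\rm good}\xi_i^*(t)^2\Big)^{1/2}\le\Lambda^{-1}Ae^{\Lambda t}.
\end{equation}

\emph{The equation for $h$.} By \eqref{red} and Lemma \ref{shift},
\begin{align*}
Ph={}&-2M\sum\big(S[\phi_j]-\bar S_j(\cdot-\xi_j)\big)-M\sum\big(Z_j(\cdot-\xi_j)-Z_j\big)+M\sum O(w_jr_j^{-3})\\
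&-\Big(M\sum Z_j-\E Z\Big)-2(\E\bar S-S_f)+O\big(|\psi|(1+|S|+|\nabla\pa\psi|)+|\pa\psi|^2\big).
\end{align*}
We use \eqref{psic}, \eqref{taylor} and Lemmas \ref{body}(c),(e) and \ref{rand}(b) to write $Ph=f_0+f_1+f_2$, where
\begin{align*}
|f_0|&\les M\sum_{\rm good}\bar r_j^{-3}(w_j+|u_j|)+\varrho|h|+\varrho M\sum_{\rm good}\xi_j^*\bar r_j^{-2},\\
|f_1|&\les L\sigma\varrho+|\psi||\nabla\pa h|+|\pa h|^2+|\pa\psi^c|^2,\\
|f_2|&\les q\sum_j|u_j|^2+M\sum_{\rm bad}\big(r_j^{-3}(w_j+|u_j|+|\psi|)+|Z_j(\cdot-\xi_j)-Z_j|\big).
\end{align*}
By Cauchy--Schwarz, $(M\sum\bar r_j^{-3}b_j)^2\le\varrho M\sum\bar r_j^{-3}b_j^2$ for any $b_j$. Also $\int\varrho\bar r_j^{-2}dx\les LM\sum_i\bar r_{ij}^{-2}\les L$. Hence
\[
\|f_0(t)\|_{L^2_{1/\varrho}}\les L^{1/2}\mathcal W(t).
\]
By \eqref{B2}, \eqref{interp} and \eqref{psi}, the three quadratic terms in $f_1$ are $\lap s^{1/3}\sigma+s^2\ll\sigma$ in $L^2L^2$. Thus $f_1$ is $\prec\sigma$ in $L^2L^2_{1/\varrho}$. The bad bodies contribute $\lap Mn\sqrt s\ll\sigma^2$ to the $L^1$ norm of $f_2$, so
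\begin{equation}\label{f2}
\|f_2\|_{L^\infty L^1}\les M\sum_jw_j^2+\sigma^2\ll\ep\sigma.
\end{equation}
Lemma \ref{wave} applies; its regularity hypothesis follows from \eqref{B1} and \eqref{red}. Each term of $\varrho$ is translated with bounded speed, so $\frac d{dt}\|h\|_{L^2_\varrho}\les\|\pa h\|_{L^2_\varrho}$. We conclude that
\begin{equation}\label{hA}
\sup_{t'\le t}\|h\|_{L^2_\varrho}+\int_0^t\|\D h\|_{L^2_\varrho}\les L^{3/2}\Lambda^{-2}Ae^{\Lambda t}+N^{C\delta_0}\sigma.
\end{equation}

\emph{The good bodies.} For good $i$, apply Proposition \ref{comp} with the true solution \eqref{true} as $U_2$, and with
\[
U_1=\bar U_i+v_i[\bar\psi],\qquad e_1=c'(\bar g)\bar\psi,\qquad m_1=m_i[\bar\psi].
\]
By Lemma \ref{rand}(b),(g) we have $\varsigma\prec\sigma+k_i$. As $i$ is not slow, $\varsigma\le\ep$. The residual satisfies $\|\rr_1\|\les\ep^2+\varsigma^2/\ep$. Since $\int(\|e\|_\infty+\ep\|\pa e\|_\infty)dt\les\ep$, the terms with $\vartheta$ contribute $O(\varsigma+\ep^3)$. Moreover
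\[
|\D e|\les\Gamma w_i+\|\psi\|_\infty\|\D\psi\|_\infty+|(\D\psi)(\cdot+\xi_i)-\D\bar\psi|,
\]
and the middle term has time integral $\lap\sigma s^{1/3}\ll\sigma$. Gronwall's inequality gives
\begin{equation}\label{wi}
w_i(t)\les N^{C\delta_0}(\sigma+k_i)+\int_0^t|(\D\psi)(\cdot+\xi_i)-\D\bar\psi|_\loc\,dt'.
\end{equation}
Let $\mathcal A$ be any set of indices such that $\xi_j^*\le\ep$ for $j\notin\mathcal A$. For $i\notin\mathcal A$, Lemma \ref{shift} gives
\begin{equation}\label{pair}
|(\D\psi^c)(\cdot+\xi_i)-\D\bar\psi|_\loc\les\xi_i^*+sw_i+\sum_{j\notin\mathcal A\cup\{i\}}M\bar r_{ij}^{-3}(\xi_i^*+\xi_j^*)+b_i,
\end{equation}
where the first two terms come from $\E K$ and from $j=i$, and
\[
b_i=M\sum_{j\in\mathcal A}\big((\ep+|\bar X_i-X_j|)^{-2}+\bar r_{ij}^{-2}\big).
\]
Take for $\mathcal A$ the set of bad bodies. By \eqref{kstar} and Lemma \ref{rand}(e), $\int b_idt\prec s$. By Lemma \ref{rand}(a), $\sum_ib_i\les n$. Hence
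\[
M\sum_i\Big(\int b_i\,dt\Big)^2\prec Mns\ll\sigma^2.
\]
The first two terms of \eqref{pair} are $O(w_i)$ and are removed by Gronwall's inequality. On each window, the symmetric matrix $M\int_J\bar r_{ij}^{-3}dt$ with good indices $i\ne j$ has norm $O(L|J|)$, by Lemma \ref{rand}(d) and Schur's test. By \eqref{xiA}, the time integral of the third term is therefore $O(L\Lambda^{-2}Ae^{\Lambda t})$ in the root mean square. By Minkowski's inequality, $h$ contributes at most $C\int_0^t\|\D h\|_{L^2_\varrho}$ to the root mean square of \eqref{wi}. Together with \eqref{hA} this gives
\[
A\les N^{C\delta_0}\sigma+L^{3/2}\Lambda^{-2}A.
\]
Since $L^{3/2}\Lambda^{-2}=L^{-1/10}$, we obtain $A\prec\sigma$. Lemma \ref{wave} now gives \eqref{hest}.

\emph{All bodies.} Let $a_i$ be defined like $\bar a_i$, with $r_i$ in place of $\bar r_i$ and with the time integral taken up to the current time. By \eqref{hest}, $a_i\prec\sqrt s$. By \eqref{psic}, \eqref{kstar} and Lemma \ref{rand}(e), every body satisfies
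\begin{equation}\label{force}
\int|(\D\psi^c)(\cdot+\xi_i)|_\loc\,dt\prec s.
\end{equation}
Proposition \ref{comp} with $U_1=\bar U_i$, followed by Gronwall's inequality, gives
\begin{equation}\label{crude}
w_i\prec s+a_i\prec\sqrt s=\sigma/\ep.
\end{equation}
So the bad bodies add $\prec Mns\ll\sigma^2$ to $M\sum w_i^2$, and the left side of \eqref{B2} is $\prec\sigma$. The claim about $Ph$ follows from $\varrho\prec q$ and \eqref{f2}.
\end{proof}

\subsection{Estimates of the Centers}
The bound \eqref{crude} only gives $|\xi_i|\prec\sqrt s$. We improve it by means of the conservation law. Put
\[
c_i=\iint r_i^{-2}|Ph|\,dx\,dt,\qquad\mathcal J_i(t_*)=\int_0^{t_*}\!\!\int\bar T_i^{\mu\nu}(t,x-\xi_i)B^\lambda\pa_\lambda\psi^c_{\mu\nu}\sqrt{|\bar g|}\,dx\,dt.
\]

\begin{lem}\label{center}
For every $i$ and $t_*\le T_*$, with $a_i$ and $c_i$ taken over $[0,t_*]$,
\[
|\xi_i(t_*)|\les\int_0^{t_*}|\xi_i|dt+|\mathcal J_i(t_*)|+N^{C\delta_0}(a_i^2+c_i)+\ep N^{-\delta}.
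\]
\end{lem}
\begin{proof}
We omit the index $i$. Since $T=T[\phi]$ is divergence free for $g$,
\[
\Big[\int T^0{}_\nu B^\nu\sqrt{|g|}\,dx\Big]_0^{t_*}=\frac12\int_0^{t_*}\!\!\int T^{\mu\nu}(\mathcal L_B\bar g+\mathcal L_B\psi)_{\mu\nu}\sqrt{|g|}\,dx\,dt.
\]
We evaluate the terms by \eqref{taylor} and Lemma \ref{body}(b). Let $\mathsf w=w(t_*)+\|\psi\|_\infty+\ep$. By \eqref{psi} and \eqref{crude}, errors $O(\mathsf w^2)$ are acceptable, and so are errors $\ll\ep$.

At $t=0$ the flux is $\prec\sigma$, by \eqref{h0} and because $B$ is orthogonal to the geodesic. At $t=t_*$ the field $B$ vanishes at $\bar X$, and the flux is
\[
-y^a(t_*,\bar X+\xi)+O(\mathsf w^2).
\]
These three numbers control $|\xi(t_*)|$. As $\mathcal L_B\bar g$ vanishes on the geodesic, it contributes $O(\int|\xi|dt+\mathsf w^2)$. In the term with $\mathcal L_B\psi$ we replace $T\sqrt{|g|}$ by $\bar T(t,x-\xi)\sqrt{|\bar g|}$. By \eqref{force} the error is $\prec\mathsf w(s+a)+\mathsf w^2$. The part of $\mathcal L_B\psi$ without derivatives of $\psi$ contributes $\les\|\psi\|_{L^1L^\infty}\ll\ep$. There remain $\mathcal J(t_*)$ and
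\[
\mathcal I=\int_0^{t_*}\!\!\int\bar T^{\mu\nu}(t,x-\xi)B^\lambda\pa_\lambda h_{\mu\nu}\sqrt{|\bar g|}\,dx\,dt.
\]

Let $\hat K$ be the trace reversal of $K$ with raised indices. Lemma \ref{shift} holds for it too, so for each component
\[
-2\bar T^{\mu\nu}(t,x-\xi)=\Box_{\bar g}(\hat K^\xi)^{\mu\nu}+O(r^{-2}+wr^{-3}).
\]
The error $wr^{-3}$ contributes $\prec wa$ to $\mathcal I$. For functions $\varphi_1,\varphi_2$, the polarized energy identity reads
\[
\Box_{\bar g}\varphi_1\,B\varphi_2+\Box_{\bar g}\varphi_2\,B\varphi_1=\mathrm{div}\,O(|B||\pa\varphi_1||\pa\varphi_2|)+O(|\pa\varphi_1||\pa\varphi_2|).
\]
Applied to the components of $\hat K^\xi$ and $h$, it gives
\[
|\mathcal I|\prec c+wa+\iint r^{-2}|\D h|+\int_{t=0}r^{-2}|\pa h|+\int_{t=t_*}(r+\ell)r^{-2}|\pa h|.
\]
Split the double integral at $r=\ep^{2/3}$. Use $\|\D h\|_{L^2L^\infty}$ inside and $\|\D h\|_{L^\infty L^2}$ outside. By \eqref{hest} the result is $\prec\sigma\ep^{-1/3}\ll\ep$. The integral at $t=0$ is $\prec\sigma$ by \eqref{h0}. The last one is $\prec(1+\ell\ep^{-1/2})\sigma\prec\sigma$.
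\end{proof}

\begin{prop}\label{count}
All bodies satisfy $\xi_i^*\prec s$. All but at most $n$ satisfy $\xi_i^*\prec\ep N^{-\delta}$.
\end{prop}
\begin{proof}
For every body, $a_i^2\prec s$, and $|\mathcal J_i|\prec s$ by \eqref{force}. By Proposition \ref{mean},
\[
c_i\prec q^{1/2}\sigma\ep^{-1/2}+\sigma^2\ep^{-2}=2s.
\]
Lemma \ref{center} and Gronwall's inequality give the first claim.

Let $\bar c_i$ be defined like $c_i$, with $\bar r_i$ in place of $r_i$, and take $\bar a_i$ and $\bar c_i$ over $[0,T_*]$. Let $|\mathcal A|\le n$. Since $\int\bar r_i^{-2}\bar r_j^{-2}dx\les\bar r_{ij}^{-1}$, Lemma \ref{rand}(e),(a) and H\"older's inequality give
\[
\Big\|\sum_{\mathcal A}\bar r_i^{-2}\Big\|^2_{L^2L^2}\prec\frac{|\mathcal A|}\ep,\qquad\sum_{\mathcal A}\bar r_i^{-2}\le|\mathcal A|^{1/3}(N\varrho)^{2/3}\prec\frac{|\mathcal A|^{1/3}}{\ep^2}.
\]
By Proposition \ref{mean} we therefore have
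\[
\sum_{\mathcal A}\bar c_i\prec s|\mathcal A|^{1/2},\qquad\sum_{\mathcal A}\bar a_i^2\prec s.
\]
If every $i\in\mathcal A$ has $\bar c_i>\ep N^{-\delta}$, it follows that $|\mathcal A|\prec q^2N^{2\delta}$. If every $i\in\mathcal A$ has $\bar a_i^2>\ep N^{-\delta}$, then $|\mathcal A|\prec qN^\delta$. Both bounds are less than $n$, so they bound the total number of such bodies.

Let $\mathcal E$ consist of these bodies, the slow bodies, and all bodies connected to them in the graph of Lemma \ref{rand}(f). Then $|\mathcal E|\prec q^2N^{4\delta}$, so $|\mathcal E|\le n$. Put $\Xi(t)=\max_{i\notin\mathcal E}\xi_i^*(t)$, and work on the largest interval on which $\Xi\le\ep$. For $i\notin\mathcal E$ we then have
\[
a_i^2+c_i\les\bar a_i^2+\bar c_i\les\ep N^{-\delta}.
\]
Changing variables in $\mathcal J_i$ gives
\[
|\mathcal J_i(t_*)-\bar{\mathcal J}_i(t_*)|\les\int_0^{t_*}|\xi_i|+(t_*-t+\ep)\,|(\D\psi^c)(\cdot+\xi_i)-\D\bar\psi|_\loc\,dt.
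\]
By Lemma \ref{rand}(g), $|\bar{\mathcal J}_i|\prec\ep N^{-\delta}$. We use \eqref{pair} with $\mathcal A=\mathcal E$. No edge joins $i$ to $\mathcal E$, so Lemma \ref{rand}(e) gives $\int b_idt\prec\ep N^{-\delta}$. By \eqref{crude}, $sw_i\prec s^2+a_i^2$. The sum over $j$ is estimated on each window by Lemma \ref{rand}(d). With $A'=\sup e^{-\Lambda t}\Xi(t)$, Lemma \ref{center} now yields
\[
A'\les N^{C\delta_0}\ep N^{-\delta}+(\Lambda^{-1}+L\Lambda^{-2})A'.
\]
Thus $\Xi\prec\ep N^{-\delta}$. By continuity this holds on all of $[0,T_*]$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Since $\delta_0$ is much smaller than $\delta$, Propositions \ref{high}, \ref{mean} and \ref{count} strictly improve \eqref{B1}, \eqref{B2} and \eqref{B3}. The solution and its modulation parameters therefore continue to $[0,T]$, and the solution solves \eqref{EQ} by Section 5. Statement (1) follows from \eqref{B2} and \eqref{psi}. Statements (2) and (3) follow from \eqref{B2} and \eqref{B3}. Admissible data exist by Theorem \ref{data} below. \qed

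\section{Existence of Initial Data}
\begin{thm}\label{data}
With probability tending to one, admissible initial data exist.
\end{thm}
We perturb the data of $\bar g+\bar\psi$. On a compact slice the linearized constraints may have a cokernel \cite{FM}. We remove it by slightly changing the momenta $\pi_i$.

\begin{proof}
Let $\mathbf n$ be the unit normal to $t=0$. The unknown is $\mathsf x=(\mathsf x_1,\mathsf x_2,b)$. We add $\mathsf x_1$ and $\mathsf x_2$ to the first and second fundamental forms of $\bar g+\bar\psi$. The entry $b$ is a spacetime vector field along $t=0$, taken from a finite dimensional space $\mathcal K$ of smooth fields chosen below, and we set
\[
\phi_i=\bar\phi_i,\qquad\pi_i=\bar\pi_i+\ep b^\mu\pa_\mu\bar\phi_i.
\]
Let $\Psi(\mathsf x)=(G-M\sum T[\phi_i])(\mathbf n,\cdot)$ be the constraint map. We measure $(\mathsf x_1,\mathsf x_2)$ in $W^{1,4}\times L^4$ and $\Psi$ in $W^{-1,4}$, in each case together with the derivatives $(\ep\nabla)^l$, $l\le k$. The space $W^{1,4}$ is an algebra and acts on $W^{-1,4}$ by multiplication, and $L^2\subset W^{-1,4}$. So the geometric part of $\Psi$ is a smooth map, uniformly in $N$.

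\emph{The error at $\mathsf x=0$.} We have
\[
G(\bar g+\bar\psi)-M\sum T[\phi_j]=\Big(M\sum(G'(\bar g)K_j-\bar T_j)-\E(G'(\bar g)K-\bar T)\Big)+(T_f-\E\bar T)+O(|\bar\psi|\varrho+|\pa\bar\psi|^2).
\]
By Lemmas \ref{body} and \ref{rand}(b), and since $s^2\ll\sigma$, this is $O(L\sigma\varrho)$ together with its derivatives $(\ep\nabla)^l$. The kernel of $(1-\Delta)^{-1/2}$ is $O(|x|^{-2})$, and $|x|^{-2}*\varrho\les LM\sum\bar r_j^{-2}\les L$. Hence $\|\Psi(0)\|\les L^2\sigma$.

\emph{The linearization.} The matter part of $\Psi$ is a finite sum of products of three factors: a smooth function of the spatial metric, a polynomial in the coordinates of $b$, and an average $M\sum a_j$ of a phase invariant density $a=O_S(\ep^{-3})$. As in Lemma \ref{body}(e), $\E a$ converges in $C^\infty$. Lemma \ref{rand}(b), applied to $(1-\Delta)^{-1/2}a$, shows that $M\sum a_j-\E a\to0$ in our norm. Hence, for $\|\mathsf x\|\le L^3\sigma$, the derivative $\Psi'(\mathsf x)$ differs by $o(1)$ from an operator
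\[
\mathsf x\mapsto\mathcal L_0(\mathsf x_1,\mathsf x_2)+\mathcal L_1b
\]
with smooth coefficients independent of $N$. Here $\mathcal L_0$ is the linearized vacuum constraint operator at the data of $\bar g$, plus a term of order zero in $\mathsf x_1$. It does not depend on $\mathcal K$.

Let $\bar\gamma$ be the spatial metric of $\bar g$. Restricted to $\mathsf x_1=\varphi\bar\gamma$ and $\mathsf x_2=\mathcal L_W\bar\gamma-(\mathrm{div}\,W)\bar\gamma$, the operator $\mathcal L_0$ is elliptic in $(\varphi,W)$. So its range is closed, and its cokernel is finite dimensional and smooth. Let $\mathcal K$ be this cokernel, with its elements regarded as vector fields $b=\nu\mathbf n+W$. They satisfy
\[
|\mathcal L_W\bar\gamma|\les|\nu|,\qquad|\nabla^2\nu|\les|\nu|+|\nabla\nu|+|W|+|\nabla W|.
\]
The first relation comes from a linear equation with smooth coefficients, and differentiating it expresses $\nabla^2W$ through lower derivatives. So $(b,\nabla b)$ solves a linear ordinary differential equation along each curve, and an element of $\mathcal K$ which vanishes on an open set is zero.

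For $b\in\mathcal K$, direct differentiation in $\pi_i$ gives
\[
-\int(\mathcal L_1b)(b)\sqrt{\bar\gamma}\,dx=\lim_{N\to\infty}\E\,(\ep b^\mu\pa_\mu\bar\phi,\ep b^\mu\pa_\mu\bar\phi)\ge c\int|b|^2d\mu_0,
\]
because $i\omega Q$ and the $\pa_aQ$ are linearly independent over the reals. The support of $\mu_0$ projects onto a set with nonempty interior, so this form is positive definite on $\mathcal K$. Therefore $\mathcal L_0+\mathcal L_1$ is onto. A right inverse is given by an inverse of the elliptic restriction modulo its cokernel, plus a smoothing operator of finite rank. It is bounded from $W^{l-1,4}$ to $W^{l+1,4}\times W^{l,4}\times\mathcal K$ for every $l$, and hence uniformly in our norms.

\emph{Conclusion.} The contraction principle gives a zero of $\Psi$ with $\|\mathsf x\|\les L^2\sigma$. We keep the lapse and shift of $\bar g+\bar\psi$, and determine their time derivatives from the gauge condition, which is algebraic in them. By Lemmas \ref{body}(c) and \ref{rand}(b), $\mathcal G(\bar g+\bar\psi)=O(L\sigma)$ together with its derivatives $(\ep\nabla)^l$. So these time derivatives change by $O(L^2\sigma)$ in the norm of Definition \ref{adm}, and the data are admissible.
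\end{proof}

\begin{thebibliography}{99}\small
\bibitem{And} H. Andr\'easson, The Einstein--Vlasov system/kinetic theory, Living Rev. Relativity 14 (2011), 4.
\bibitem{BL} H. Berestycki and P.-L. Lions, Nonlinear scalar field equations I, Arch. Rational Mech. Anal. 82 (1983).
\bibitem{BH} W. Braun and K. Hepp, The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles, Comm. Math. Phys. 56 (1977).
\bibitem{CB} Y. Choquet-Bruhat, General Relativity and the Einstein Equations, Oxford, 2009.
\bibitem{Dob} R. Dobrushin, Vlasov equations, Funct. Anal. Appl. 13 (1979).
\bibitem{EK} Y. Elskens and M. Kiessling, Microscopic foundations of kinetic plasma theory: the relativistic Vlasov--Maxwell equations and their radiation-reaction-corrected generalization, arXiv:1910.11951.
\bibitem{FP} M. Feistl-Held and P. Pickl, On the mean-field limit for the Vlasov--Poisson system, preprint, 2025.
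\bibitem{FM} A. Fischer and J. Marsden, Linearization stability of the Einstein equations, Bull. Amer. Math. Soc. 79 (1973).
\bibitem{GT} R. Geroch and J. Traschen, Strings and other distributional sources in general relativity, Phys. Rev. D 36 (1987).
\bibitem{Go} F. Golse, The mean-field limit for a regularized Vlasov--Maxwell dynamics, Comm. Math. Phys. 310 (2012).
\bibitem{Gr} P. Gra\ss, Microscopic derivation of Vlasov equations with singular potentials, thesis, LMU Munich, 2019.
\bibitem{GSS} M. Grillakis, J. Shatah and W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987).
\bibitem{Ha} A. Harte, Approximate spacetime symmetries and conservation laws, Class. Quantum Grav. 25 (2008).
\bibitem{HL} Z. He and Z. Lin, The Newtonian mean-field limit with independent initial data, arXiv:2612.43694.
\bibitem{Hi} P. Hintz, Gluing small black holes along timelike geodesics I--III, preprints, 2023--2024.
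\bibitem{HLuk} C. Huneau and J. Luk, High-frequency backreaction for the Einstein equations under $\mathbb U(1)$ symmetry: from Einstein-dust to Einstein--Vlasov, arXiv:2506.21779.
\bibitem{Ko} M. Korzy\'nski, Backreaction and continuum limit in a closed universe filled with black holes, Class. Quantum Grav. 31 (2014).
\bibitem{La} D. Lazarovici, A particle approximation for the relativistic Vlasov--Maxwell dynamics, preprint, 2016.
\bibitem{LP} D. Lazarovici and P. Pickl, A mean field limit for the Vlasov--Poisson system, Arch. Rational Mech. Anal. 225 (2017).
\bibitem{LR} M. Lewin and S. Rota Nodari, The double-power nonlinear Schr\"odinger equation and its generalizations: uniqueness, non-degeneracy and applications, Calc. Var. PDE 59 (2020); arXiv:2006.02809.
\bibitem{Mo} C. Morawetz, Time decay for the nonlinear Klein--Gordon equation, Proc. Roy. Soc. A 306 (1968).
\bibitem{Mu} S. Mulherkar, Random constructions for sharp estimates of Mizohata--Takeuchi type, arXiv:2506.05624.
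\bibitem{Pi} I. Pinelis, Optimum bounds for the distributions of martingales in Banach spaces, Ann. Probab. 22 (1994).
\bibitem{So} C. Sogge, Fourier Integrals in Classical Analysis, second edition, Cambridge, 2017.
\bibitem{St1} D. Stuart, Modulational approach to stability of non-topological solitons in semilinear wave equations, J. Math. Pures Appl. 80 (2001).
\bibitem{St2} D. Stuart, Geodesics and the Einstein nonlinear wave system, J. Math. Pures Appl. 83 (2004).
\bibitem{Tr} J. Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012).
\bibitem{We} M. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985).
\bibitem{Ya} S. Yang, On the geodesic hypothesis in general relativity, Comm. Math. Phys. 325 (2014).
\end{thebibliography}
\end{document}
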